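\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{exemple}[theo]{Example}
\numberwithin{equation}{section}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Gb}{\mathbf{G}}\newcommand{\Lb}{\mathbf{L}}
\newcommand{\Mb}{\mathbf{M}}\newcommand{\Hb}{\mathbf{H}}
\newcommand{\Zb}{\mathbf{Z}}\newcommand{\eu}{\mathbf{eu}}
\newcommand{\AC}{\mathcal{A}}\newcommand{\ZC}{\mathcal{Z}}
\newcommand{\SC}{\mathcal{S}}\newcommand{\MC}{\mathcal{M}}
\newcommand{\FG}{\mathfrak{F}}
\newcommand{\reg}{\mathrm{reg}}\newcommand{\att}{\mathrm{att}}
\newcommand{\rep}{\mathrm{rep}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Ind}{Ind}
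\DeclareMathOperator{\Tor}{Tor}
\newcommand{\boite}[1]{\medskip\begin{center}\fbox{\begin{minipage}{0.85\textwidth}#1\end{minipage}}\end{center}\medskip}

\begin{document}

\title{Unipotent blocks and symplectic leaves of Calogero-Moser spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bonnaf\'e's conjecture relating the $d$-Harish-Chandra series of
unipotent characters of a finite reductive group to the Poisson geometry of the
Calogero-Moser space of its Weyl group. Each series determines a symplectic leaf
of a fixed locus in this space. The normalization of the closure of the leaf is
the Calogero-Moser space of the relative Weyl group, at the parameter of the
cyclotomic Hecke algebra of the series. Its $\C^\times$-fixed points record the
families of the characters in the series.
\end{abstract}

\maketitle

Let $\Gb$ be a connected reductive group defined over $\mathbb{F}_q$, with
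Frobenius endomorphism $F$. Its Weyl group $W$ acts on the complexified
cocharacter lattice $V$, and $F$ acts there as $q\phi$, with $\phi$ of finite
order. For each $d\ge1$, Brou\'e, Malle and Michel~\cite{BMM} have divided the
unipotent characters of $\Gb^F$ into {\it $d$-Harish-Chandra series}, indexed by
the conjugacy classes of $d$-cuspidal pairs $(\Lb,\lambda)$. These series are the
unipotent $\ell$-blocks when $\ell$ is large and $q$ has order $d$ modulo $\ell$.
The members $\rho_\psi$ of a series are labelled by the irreducible characters
$\psi$ of a complex reflection group $W_\Gb(\Lb,\lambda)$. Their degrees are
governed by a cyclotomic Hecke algebra of this group~\cite{BM}, whose exponents
form a parameter $k_{\Lb,\lambda}$.

Let $\ZC$ be the Calogero-Moser space of $W$ at equal parameters~\cite{EG}. It is
a Poisson variety with a $\C^\times$-action, and each $\chi\in\Irr(W)$ gives a
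fixed point $p_\chi$~\cite{gordon}. If $\zeta$ is a primitive $d$-th root of
unity, then $\tau=\zeta^{-1}\phi$ acts on $\ZC$. For split $\Gb$, the fixed locus
$\ZC^\tau$ is $\ZC^{\mu_d}$. The main conjecture of Bonnaf\'e's
survey~\cite[\S12]{cm-unip} is that the series, with their Hecke parameters and
their division into families, can be read from the symplectic leaves of
$\ZC^\tau$. This paper proves it. We shall see that $p_\chi$ depends only on the
Lusztig family of $\chi$ (Proposition~\ref{prop:familles}), so that every
unipotent character $\rho$ defines a point $p_\rho$.

\bigskip
\noindent{\bf Theorem A.~---} {\it Let $(\Lb,\lambda)$ be a unipotent
$d$-cuspidal pair of $\Gb$. Let $W'=W_\Gb(\Lb,\lambda)$, acting on the
$\zeta$-eigenspace $U$ attached to the center of $\Lb$.
\begin{itemize}
\item[(a)] The point $p_\lambda$ is cuspidal. It therefore determines a
symplectic leaf $\SC_{\Lb,\lambda}$ of $\ZC^\tau$, of dimension $2\dim U$.
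\item[(b)] There is a $\C^\times$-equivariant Poisson morphism
$$\iota:\ZC_{k_{\Lb,\lambda}}(U,W')\longrightarrow\overline{\SC}_{\Lb,\lambda}$$
which is the normalization of $\overline{\SC}_{\Lb,\lambda}$.
\item[(c)] The $\C^\times$-fixed points of $\overline{\SC}_{\Lb,\lambda}$ are the
points $p_\rho$, for $\rho$ in the series of $(\Lb,\lambda)$. For each such point
$r$,
$$\sum_{p_\rho=r}\la R_\Lb^\Gb\lambda,\rho\ra^2=\sum_{\iota(p_\psi)=r}\psi(1)^2.$$
\item[(d)] For any labelling of the series compatible with Lusztig induction
(see~\S\ref{sub:rappels}), we have $\iota(p_\psi)=p_{\rho_\psi}$ for all
$\psi\in\Irr(W')$.
\end{itemize}}
\bigskip

In the other direction, we show that every irreducible component of $\ZC^\tau$ is
one of the $\overline{\SC}_{\Lb,\lambda}$ (Corollary~\ref{coro:composantes}).

The evidence gathered in~\cite{cm-unip} concerns type $A$ (building
on~\cite{maksimau}), the classical types for $d=1$, and the types $B_2$ and $G_2$
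at the Coxeter number. The one result there which applies to all types is Theorem~A
of~\cite{regular}: for regular $d$ and the principal series, it gives one
inclusion in the first sentence of~(c). Cuspidal points for $d=1$ were determined
in the classical types in~\cite{BT}. The statements of~\cite{cm-unip} take as their
starting point the Gordon-Martino conjecture~\cite{GM}, which we do not assume.
We do not prove its other half, namely that distinct Lusztig families give
distinct points.

Sections~\ref{sec:cusp} to~\ref{sec:gaudin} deal with arbitrary complex
reflection groups and parameters. We first show that a class function which is
``cuspidal'' and belongs to one family comes from finite dimensional modules over
the Cherednik algebra. This uses twisted traces of Verma modules, as
in~\cite{ES}. Such a function then determines a leaf and computes its parameter.
Here we follow~\cite{regular} in taking traces on eigenspaces of the Gaudin
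operators of~\cite{BR}, and we compare two varieties in codimension one, as is
done for Coulomb branches in~\cite{BFN}. Finally, a topological argument shows that
a Gaudin spectrum is determined by its limits along towers of parabolic
subgroups. Such towers were introduced in~\cite{CD} and related to Lusztig's
Fourier transform in~\cite{michel}. Unipotent characters enter only in
Section~\ref{sec:unip}.

\bigskip
\noindent{\bf General notation.} Homology has complex coefficients. If a group
$\Gamma$ acts on a vector space, then $\Gamma_U$ is the subgroup fixing a subspace
$U$ pointwise. Orthogonal complements are taken for an invariant Hermitian
product, and $U^*$ is identified with the annihilator of $U^\perp$. The fiber at
$v$ of a $\C[V]$-module $M$ is written $M_v$.

\section{Set-up}

\boite{{\bf Hypothesis and notation.} {\it In Sections 1 to 4, $W$ is any finite
group generated by reflections of a complex vector space $V$, and $\AC$ is a finite
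$W$-stable set of hyperplanes which includes the reflecting ones.}}

\subsection{About $W$}
For $H\in\AC$, choose $\alpha_H\in V^*$ with kernel $H$ and
$\alpha_H^\vee\in H^\perp$ with $\la\alpha_H^\vee,\alpha_H\ra=1$. Put
$e_H=|W_H|$; the value $1$ is allowed. A {\it parameter} is a $W$-invariant family
$k=(k_{H,j})$ of complex numbers, with $H\in\AC$ and
$j\in\mathbb{Z}/e_H\mathbb{Z}$. We fix one, and for a subspace $U$ of $V$ we put
$$\varepsilon_{H,j}=\frac1{e_H}\sum_{w\in W_H}\det(w)^jw,\qquad
a_H=\sum_je_Hk_{H,j}\,\varepsilon_{H,j},\qquad\omega_U=\sum_{H\supset U}a_H.$$
The element $\omega_U$ is central in $\C W_U$. We write $c(\chi)$ for the scalar
by which $\omega_0$ acts on $\chi\in\Irr(W)$. The complement of the hyperplanes of
$\AC$ is $V_\reg$, and $T^*V_\reg=V_\reg\times V^*$.

\subsection{Rational Cherednik algebra}
The facts recalled in this subsection and the next two can be found
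in~\cite{EG,gordon,BR}. The $\C[\hbar,\kappa]$-algebra $\Hb_{\hbar,\kappa}$ is
generated by $\C[V]\rtimes W$ and $\C[V^*]\rtimes W$, with relations
$$[y,x]=\hbar\la y,x\ra+\kappa\sum_{H,j}e_H(k_{H,j}-k_{H,j+1})
\la y,\alpha_H\ra\la\alpha_H^\vee,x\ra\,\varepsilon_{H,j}\qquad(y\in V,\ x\in V^*).$$
As a module it is $\C[\hbar,\kappa]\otimes\C[V]\otimes\C W\otimes\C[V^*]$. It is
graded by $\deg x=1$ and $\deg y=-1$. The Euler element
$\eu=\sum x_iy_i+\kappa\omega_0$, where $(x_i)$ and $(y_i)$ are dual bases,
satisfies $[\eu,h]=\hbar\deg(h)h$.

We write $\Hb=\Hb_{0,1}$. For $y\in V$, let $\xi_y$ be the function
$(v,\xi)\mapsto\la y,\xi\ra$. The Dunkl embedding
\begin{equation}\label{eq:dunkl}
\Hb\hookrightarrow\C[T^*V_\reg]\rtimes W,\qquad
y\longmapsto\xi_y-\sum_{H\in\AC}\frac{\la y,\alpha_H\ra}{\alpha_H}\,a_H
\end{equation}
becomes an isomorphism over $V_\reg$. It sends $\eu$ to the function
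$\la v,\xi\ra$.

\subsection{Calogero-Moser space}
The center $\Zb$ of $\Hb$ is a normal domain, and its spectrum is the
Calogero-Moser space $\ZC=\ZC_k(V,W)$. We view $\Zb$ as a Poisson subalgebra of
$\C[T^*V_\reg]^W$, so that $T^*V_\reg/W$ is open in $\ZC$. The action
$t\cdot(v,\xi)=(tv,t^{-1}\xi)$ of $\C^\times$ extends to $\ZC$, with Hamiltonian
$\eu$. The subalgebras $\C[V]^W$ and $\C[V^*]^W$ give a finite flat morphism
$$(\pi,\varpi):\ZC\longrightarrow V/W\times V^*/W.$$
The attracting and repelling sets of the action are $\ZC^\att=\varpi^{-1}(0)$ and
$\ZC^\rep=\pi^{-1}(0)$.

For the filtration by the degree in $\xi$, the associated graded algebra of $\Zb$
is $\C[V\times V^*]^W$, and each homogeneous $h\in\C[V^*]^W$ is its own symbol.
Consequently:
\begin{equation}\label{eq:symbole}
\text{\it an element of $\Zb$ of degree $-m$, and of degree $\le m$ in $\xi$, lies in $\C[V^*]^W$.}
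\end{equation}
If $V$ is a line with coordinate $x$, $\AC=\{0\}$ and $|W|=e$, then
\begin{equation}\label{eq:rang1}
\Zb=\C\Bigl[x^e,\ \eu,\ x^{-e}\prod_j(\eu-ek_j)\Bigr].
\end{equation}

\subsection{Calogero-Moser families}
For a $W$-module $E$, the Verma module is
$\Delta(E)=\Hb\otimes_{\C[V^*]\rtimes W}E=\C[V]\otimes E$, where $V$ acts on $E$ by
zero. If $\chi\in\Irr(W)$, then $\Zb$ acts on $\Delta(\chi)_0$ through a
$\C^\times$-fixed point $p_\chi$, and the whole support of $\Delta(\chi)$ is
attracted to $p_\chi$. Every fixed point $p$ arises in this way. Its
{\it Calogero-Moser family} is $\FG_p=\{\chi\mid p_\chi=p\}$, on which $c(\chi)$
takes the constant value $c(p)=\eu(p)$.

\subsection{Parabolic subgroups}
Let $U$ be a subspace of $V$. The group $W_U$ acting on $U^\perp$, the hyperplanes
of $\AC$ containing $U$ and the restriction of $k$ define an algebra $\Hb_U$ and a
variety $\ZC_U$. If $W_U$ acts on all of $V$, we obtain $\C[T^*U]\otimes\Hb_U$ and
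$T^*U\times\ZC_U$ instead. Let $V^\circ$ be the complement of the hyperplanes of
$\AC$ which do not contain $U$. The exponent $\circ$ will indicate localization
over $V^\circ$. The next lemma is a form of the Bezrukavnikov-Etingof
isomorphism~\cite{BE,bellamy}.

\begin{lem}\label{lem:local}
{\rm(a)} The identity of $T^*V_\reg$ induces an isomorphism
$$(T^*U\times\ZC_U)^\circ\simeq\ZC\times_{V/W}V^\circ/W_U,$$
and hence an \'etale Poisson morphism $\gamma_U:(T^*U\times\ZC_U)^\circ\to\ZC$.

{\rm(b)} If an $\Hb$-module $M$ is free over $\C[V]$, then the subspace $M^\circ$
of $\C[V_\reg]\otimes_{\C[V]}M$ is stable under $\C[T^*U]\otimes\Hb_U$.
\end{lem}

\begin{proof}
The operators~\eqref{eq:dunkl} for $W$ and for $W_U$ differ by the terms with
$H\not\supset U$. So the operator for $W_U$ maps $M$ into $M^\circ$. It commutes
with $\C[V^\circ]^{W_U}$, and $M^\circ=\C[V^\circ]^{W_U}M$. This gives~(b).

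Apply this to $M=\Hb\cdot1\subset\C[T^*V_\reg]$. Then $M^\circ$ contains the
analogous module for $W_U$. The two are equal, since both have associated graded
module $\C[V^\circ\times V^*]$. Now $\Zb=M^W$ by the Satake
isomorphism~\cite[Theo.~3.1]{EG}, and the stabilizer of any point of $V^\circ$ lies
in $W_U$ by Steinberg's theorem. Taking invariants gives~(a).
\end{proof}

As $\ZC$ is normal and $\pi$ is flat, it follows that a function in
$\C[T^*V_\reg]^W$ belongs to $\Zb$ as soon as it is regular on
$(T^*H\times\ZC_H)^\circ$ for every $H\in\AC$.

\subsection{Action of the normalizer}
Let $\tau\in\mathrm{GL}(V)$ have finite order, normalize $W$, and preserve $\AC$
and $k$. Put $\tilde W=W\rtimes\la\tau\ra$ and $\tilde\Hb=\Hb\rtimes\la\tau\ra$.
For each $\tau$-stable $\chi\in\Irr(W)$, choose an extension $\tilde\chi$ to
$\tilde W$. These form an orthonormal basis of the class functions on $W\tau$, for
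the product
$$\la f_1,f_2\ra=\frac1{|W|}\sum_{g\in W\tau}f_1(g)\overline{f_2(g)}.$$
Inside such a bracket, a module stands for its character.

The reduced fixed locus $\ZC^\tau$ depends only on the coset $W\tau$. Its ring of
functions is a Poisson quotient of the ring of invariants $\Zb^\tau$, and it has
finitely many symplectic leaves~\cite{auto}. A point of $\ZC^\tau$ is
{\it cuspidal} if it forms a leaf by itself.

\section{Cuspidal functions}\label{sec:cusp}

Let $p\in\ZC^{\C^\times}$. A {\it cuspidal function at $p$} is a non-zero linear
combination $f$ of the $\tilde\chi$, for $\chi\in\FG_p^\tau$, such that $f(g)=0$
whenever $V^g\ne0$. To a finite dimensional $\tilde\Hb$-module $L$ we attach the
class function
$$f_L(g)=\Tr(g,L)\,\det\nolimits_{V^*}(1-g)\qquad(g\in W\tau).$$

\begin{theo}\label{theo:fini}
A cuspidal function at $p$ is a linear combination of functions $f_L$, where each
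$L$ is a finite dimensional graded $\tilde\Hb$-module on which $\Zb$ acts
through~$p$.
\end{theo}

\begin{proof}
Write the function as $f=\sum b_\chi\tilde\chi$. The Verma modules are defined
over $\Hb_{\hbar,\kappa}$; let $\Delta^j$ denote the part of degree $j$. For
$h\in\Hb_{\hbar,\kappa}\tau$ of degree $0$, put
$$T(h)=\sum_\chi b_\chi\sum_{j\ge0}\Tr\bigl(h,\Delta^j(\tilde\chi)\bigr)\,t^j,$$
and extend $T$ by zero to the other degrees. For homogeneous
$a\in\Hb_{\hbar,\kappa}$ and for $g\in W\tau$, we have
\begin{equation}\label{eq:trace}
\begin{gathered}
T(ah)=t^{\deg a}\,T(ha),\qquad
T(h\,\eu)=\bigl(\hbar t\partial_t+\kappa c(p)\bigr)T(h),\\
T(g)=f(g)/\det\nolimits_{V^*}(1-tg).
\end{gathered}
\end{equation}
If $u$ in $V$ or $V^*$ is an eigenvector of $g$ with eigenvalue $\eta$, the first
relation gives
\begin{equation}\label{eq:reduction}
(1-\eta t^{\deg u})\,T(uag)=\eta t^{\deg u}\,T([a,u]g).
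\end{equation}
By induction on the length of a monomial, $T$ takes its values in
$\C[\hbar,\kappa]\otimes\C(t)$.

{\it We claim that no $T(h)$ has a pole at $t=1$.} Let $\Pi(h)$ be the polar part
of $T(h)$ at $t=1$, and suppose that $\Pi\ne0$. Divide $\Pi$ by the largest power
of $\kappa$ which divides all its values, put $\kappa=0$, and invert $\hbar$. We
obtain a non-zero functional $\Pi_0$ on $(\mathcal{D}\rtimes W)\tau$, where
$\mathcal{D}$ is the Weyl algebra of $V$. It satisfies the first two relations
of~\eqref{eq:trace} with $\kappa=0$, and also~\eqref{eq:reduction}. Since $f$ is
cuspidal, $\Pi_0$ vanishes on $W\tau$.

Fix $g\in W\tau$. The centralizer of $g$ in $\mathfrak{gl}(V)$ acts on
$\mathcal{D}$ by commutators with elements of degree $0$ that commute with $g$. So
the functional $a\mapsto\Pi_0(ag)$ is invariant under this reductive Lie algebra.
It is therefore determined by its values on the invariants, which are the
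polynomials in the Euler elements $\mathbf{e}_\eta$ of the eigenspaces of $g$.

We show that it vanishes on these by induction on the degree $j$ of the
polynomial. If $\eta\ne1$, the factor on the left of~\eqref{eq:reduction} is
invertible at $t=1$. So the functional vanishes on the monomials of degree $j$ that
involve $\mathbf{e}_\eta$. It also vanishes on
$\eu^j=(\sum_\eta\mathbf{e}_\eta)^j$, because
$\Pi_0(g\,\eu^j)=(\hbar t\partial_t)^j\Pi_0(g)=0$. Hence it vanishes on
$\mathbf{e}_1^j$. Thus $\Pi_0=0$, and this contradiction proves the claim.

Now put $\hbar=0$ and $\kappa=1$. The graded composition factors of the
$\Delta(\tilde\chi)$ are finite dimensional and lie over $p$. Those which are not
simple over $\Hb$ contribute no trace on $\Hb\tau$. Up to shifts and twists by
characters of $\la\tau\ra$, the others form a finite list $L_1,\dots,L_m$ of
pairwise non-isomorphic simple $\Hb$-modules. So there are Laurent series $u_i(t)$
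with
$$T(h)=\sum_iu_i(t)\Tr(h\,t^{\deg},L_i).$$
By the density theorem, some $h$ acts on $L_i$ as a graded projector of rank one
and kills the other $L_{i'}$. The claim then shows that $u_i$ is a rational
function with no pole at $1$. Take $h=g$, multiply by $\det_{V^*}(1-tg)$ and put
$t=1$. The result is $f=\sum_iu_i(1)f_{L_i}$.
\end{proof}

\begin{coro}\label{coro:cusp}
If there is a cuspidal function at $p$, then $p$ is a cuspidal point of $\ZC^\tau$.
\end{coro}

\begin{proof}
Theorem~\ref{theo:fini} provides a module $L$ over $p$ and an element $g\in W\tau$
with $V^g=0$ and $\Tr(g,L)\ne0$. Consider the ideal
$$J=\{z\in\Zb^\tau\mid zg\in[\tilde\Hb,\tilde\Hb]\}$$
of $\Zb^\tau$. Taking traces on $L$ shows that it vanishes at $p$.

For $x\in V^*$ and $h\in\C[V]$ we have $[x,hg]=h(x-g(x))g$, and $1-g$ is invertible
on $V^*$. So $J$ contains the $\tilde W$-invariants without constant term in
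$\C[V]$, and likewise in $\C[V^*]$. Hence $J$ has finite codimension.

Any $z\in\Zb^\tau$ has a $\tilde W$-invariant lift $\hat z$ to $\Hb_{\hbar,1}$.
Then $\hbar^{-1}[\hat z,-]$ induces a derivation of $\tilde\Hb$ which kills $g$ and
extends $\{z,-\}$. Derivations preserve $[\tilde\Hb,\tilde\Hb]$, so $J$ is a Poisson
ideal. The maximal ideal of $p$ is a minimal prime over $J$, so it is Poisson too.
\end{proof}

\section{Symplectic leaves}\label{sec:feuilles}

\boite{{\bf Notation.} {\it In this section we fix a subspace $U\subset V^\tau$ and
put $P=W_U$. We also fix a point $p\in\ZC_U^{\C^\times}$ and a cuspidal function
$f$ at $p$ on $P\tau$. Thus $f(g)\ne0$ implies $V^g=U$. Let $N=N_W(U)/P$, and let
$W'$ be the stabilizer of $p$ in $N$. We assume that $W'$ fixes $f$ and acts on $U$
as a reflection group.}}

\subsection{Definition and statement}
The coset $P\tau$ consists of the elements of $W\tau$ fixing $U$ pointwise, and $U$
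is its space of common fixed vectors. So $N_W(U)=N_W(P\tau)$. Let $\AC'$ be the set
of hyperplanes $H\cap U$ of $U$, for $H\in\AC$ not containing $U$, and let $U_\reg$
be their complement. Define
$$\sigma:T^*U_\reg\longrightarrow\ZC^\tau,\qquad\sigma(v,\xi)=\gamma_U(v,\xi,p).$$
An element of $W$ sending one point of $U_\reg$ to another normalizes $P\tau$. So,
by Lemma~\ref{lem:local}(a), the fibers of $\sigma$ are the $W'$-orbits. By
Corollary~\ref{coro:cusp}, $T^*U\times\{p\}$ is a leaf of $(T^*U\times\ZC_U)^\tau$.
Since $\gamma_U$ is \'etale and Poisson, the image of $\sigma$ is open in a leaf
$\SC$ of $\ZC^\tau$. This is the leaf attached to $(P,p)$ in the Harish-Chandra
theory of~\cite{auto}.

If $\chi$ is a $\tau$-stable irreducible character of $W_{U'}$, for a subspace
$U'\subset U$, we put
$$m(\chi)=|\la\Res_{P\tau}\tilde\chi,f\ra|^2/\la f,f\ra.$$

\begin{theo}\label{theo:feuille}
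{\rm(a)} Let $K\in\AC'$ and $e_K=|W'_K|$. There are $e_K$ complex numbers
$k'_{K,j}$ such that, as $0$-cycles on $\C$,
$$\sum_{\chi\in\Irr(W_K)^\tau}m(\chi)\,[c(\chi)-c(p)]=\sum_j\,[e_Kk'_{K,j}].$$

{\rm(b)} Number them in any $W'$-invariant way, and let $\ZC'=\ZC_{k'}(U,W')$. Then
$\sigma$ extends to a $\C^\times$-equivariant Poisson morphism
$\iota:\ZC'\to\overline{\SC}$, which is the normalization of $\overline{\SC}$.

{\rm(c)} For every $r\in\ZC^{\C^\times}$, we have
$\sum_{\chi\in\FG_r^\tau}m(\chi)=\sum_{\iota(p_\psi)=r}\psi(1)^2$.
\end{theo}

The proof occupies the rest of this section. We shall use the following remark. If
$h\in\C[V^*]^W$ is homogeneous, then the elements which it defines in the centers
of the Cherednik algebras of $(V,W)$ and $(V,P)$ have the same symbol. Since
$\varpi(p)=0$, this gives
\begin{equation}\label{eq:dominant}
h(\sigma(v,\xi))=h(\xi)+\text{terms of lower degree in $\xi$.}
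\end{equation}

\subsection{Supports}
Let $M$ be an $\tilde\Hb$-module which is free of finite rank over $\C[V]$, and let
$v\in U_\reg$. By Lemma~\ref{lem:local}(b), the functions $\xi_y$, for $y\in U$, act
on $M_v$. They commute with $\tilde P$. We denote by $M_{v,\xi}$ their generalized
eigenspace for $\xi\in U^*$.

\begin{lem}\label{lem:support}
For all $z\in\Zb^\tau$,
$$\frac1{|P|}\sum_{g\in P\tau}\Tr(zg,M_{v,\xi})\overline{f(g)}
=z(\sigma(v,\xi))\,\la M_{v,\xi},f\ra.$$
If $\la M_{v,\xi},f\ra\ne0$, then $\sigma(v,\xi)$ lies in the support of $M$.
\end{lem}

\begin{proof}
Split $M_{v,\xi}$ into generalized eigenspaces $M_{v,\xi,r}$ for the center of
$\Hb_U$, with $r\in\ZC_U$. Only the $\tau$-fixed points $r$ contribute to the
traces. It is enough to show that $\la M_{v,\xi,r},f\ra=0$ for such a point
$r\ne p$. By Theorem~\ref{theo:fini}, we may replace $f$ by $f_L$, where $L$ is a
finite dimensional graded $\tilde\Hb_U$-module over $p$.

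For a $\tilde P$-module $E$, consider the right Verma module
$\Delta^{\mathrm r}(E)=E^*\otimes_{\C[U^\perp]\rtimes P}\Hb_U$. We work with graded
right $\tilde\Hb_U$-modules which are finitely generated over $\C[(U^\perp)^*]$.
Those which are free over this ring are filtered by shifts of right Verma modules,
as one sees by removing the submodule generated by the top degree. Every module is
a quotient of such a free one, induced from a finite dimensional submodule over
$\C[U^\perp]\rtimes\tilde P$. By Hilbert's syzygy theorem, $L^*$ has a finite
resolution by modules filtered by the $\Delta^{\mathrm r}(E)$. Comparing graded
characters shows that the alternating sum of the characters of the modules $E$ that
occur is $f_L$.

Let $M'$ be the restriction of $M^\circ$ to $v+U^\perp$. It is a module over
$\C[U^*]\otimes\tilde\Hb_U$, flat over $\C[U^\perp]$. Hence
$\Tor^{\Hb_U}_\bullet(\Delta^{\mathrm r}(E),M')$ is $E^*\otimes_PM_v$, placed in
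degree $0$. Take generalized eigenspaces at $(\xi,r)$, and then traces of $\tau$:
$$\la M_{v,\xi,r},f_L\ra=\sum_i(-1)^i\Tr\bigl(\tau,\Tor_i^{\Hb_U}(L^*,M')_{\xi,r}\bigr).$$
The center of $\Hb_U$ acts on these $\Tor$ groups through $p$, so the right side is
zero.
\end{proof}

\subsection{Induced modules}
For $v^*\in U^*$ and a $\tilde P$-module $E$, let $\C[V^*]$ act on $E$ by evaluation
at $v^*$, and induce to $\tilde\Hb$. The result is
$\C[V]\otimes\bigoplus_{w\in W/P}w\otimes E$. By~\eqref{eq:dunkl}, for $y\in U$ the
function $\xi_y$ acts on its fiber at $v\in U_\reg$ by
\begin{equation}\label{eq:gaudin}
\bigoplus_{w\in W/P}\la y,wv^*\ra\ +\sum_{H\not\supset U}
\frac{\la y,\alpha_H\ra}{\la v,\alpha_H\ra}\,a_H.
\end{equation}
Write $f$ as a combination of characters of modules $E$, and let $M(v^*)$ be the
same formal combination of the induced modules. Define a $0$-cycle on $U^*$ by
$$\mu(v,v^*)=\frac1{\la f,f\ra}\sum_\xi\la M(v^*)_{v,\xi},f\ra\,[\xi].$$
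By Lemma~\ref{lem:support}, every point $\xi$ in its support satisfies
\begin{equation}\label{eq:fibre}
h(\sigma(v,\xi))=h(v^*)\qquad\text{for all $h\in\C[V^*]^W$.}
\end{equation}

\begin{lem}\label{lem:infini}
Let $v\in U_\reg$, and let $v^*\in U^*$ have stabilizer $P$ in $W$. If $s\in\C$ is
large, then
$$\mu(v,sv^*)=\sum_{w\in W'}[\xi_w(s)],$$
where $\xi_w(s)$ is the only solution $\xi$ of~\eqref{eq:fibre} for $(v,sv^*)$ such
that $\xi/s$ is close to $wv^*$.
\end{lem}

\begin{proof}
Divided by $s$, the operators~\eqref{eq:gaudin} for $sv^*$ converge to their
diagonal part. So the rescaled eigenvalues gather near the points $(wv^*)|_U$.
Characters of $\tilde P$ are constant in continuous families, so the total weight of
the cluster near $\xi_0$ can be computed in the limit. It is
$$\frac1{|P|\la f,f\ra}\sum_{\substack{w\in W/P\\(wv^*)|_U=\xi_0}}\ \
\sum_{\substack{g\in P\tau\\w^{-1}gw\in P\tau}}f(w^{-1}gw)\overline{f(g)}.$$
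In a non-zero term, both $g$ and $w^{-1}gw$ have fixed space $U$, so $w$ normalizes
$U$. For $w\in N$, the function ${}^wf$ equals $f$ if $w\in W'$. Otherwise it belongs
to another family and is orthogonal to $f$. The total weight is therefore $1$ if
$\xi_0\in W'v^*$, and $0$ if not.

By~\eqref{eq:dominant}, the rescaled equations~\eqref{eq:fibre} converge to the
equations $h(\xi)=h(v^*)$. The map $U^*\to V^*/W$ is an immersion at the points with
stabilizer $P$. So there is at most one solution near each $\xi_0$, and it carries
the whole weight of its cluster.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:feuille}}
{\it First step: $U$ is a line and $\AC'=\{0\}$.} Let $e=|W'|$. Choose $v\in U$ and
$v^*\in U^*$ with $\la v,v^*\ra=1$, and use $X=\la v,\xi\ra$ as a coordinate on
$U^*$. By~\eqref{eq:gaudin}, the integral of $X^j$ against $\mu(v,sv^*)$ is a
polynomial in $s$ of degree at most $j$. For large $s$, this cycle consists of $e$
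points of weight one. It is unchanged when $s$ is multiplied by an $e$-th root of
unity, by the uniqueness in Lemma~\ref{lem:infini}.

Let $Q_s(X)$ be the monic polynomial with these $e$ roots. By Newton's formulas, its
coefficient of $X^{e-j}$ is a polynomial in $s^e$, of degree at most $j$ in $s$. The
roots are asymptotic to the $e$-th roots of $s^e$, so
$$Q_s(X)=Q(X)-s^e$$
for some monic polynomial $Q$ of degree $e$. The moments of $\mu(v,sv^*)$ and the
power sums of the roots of $Q-s^e$ are polynomials in $s$ which agree for large $s$.
Hence $\mu(v,0)$ is the divisor of $Q$.

On the other hand, $M(0)$ is the combination of Verma modules with character
$\Ind f=\sum_\chi\la f,\Res\tilde\chi\ra\tilde\chi$. On their fibers, $\xi_v$ acts by
$\omega_0-\omega_U$. So $\mu(v,0)=\sum_\chi m(\chi)[c(\chi)-c(p)]$. This proves~(a),
with $Q=\prod_j(X-ek'_j)$.

Let $x$ be the coordinate on $U$ with $x(v)=1$, and extend $X$ to the Euler function
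on $T^*U$. If $h\in\C[V^*]^W$ is homogeneous of degree $n$, then
$\sigma^*h=x^{-n}R(X)$ for some polynomial $R$. By~\eqref{eq:fibre}, we have
$R(X)=s^nh(v^*)$ whenever $Q(X)=s^e$ and $s$ is large. So $\sigma^*h$ is
$h(v^*)(x^{-e}Q(X))^{n/e}$ if $e$ divides $n$, and is zero otherwise.
By~\eqref{eq:rang1}, $\sigma^*$ maps $\C[V^*]^W$ into $\Zb'=\C[\ZC']$, and it clearly
does the same for $\C[V]^W$. Since $\Zb$ is integral over these two algebras and
$\Zb'$ is normal, $\sigma^*\Zb\subset\Zb'$.

{\it Second step: the general case.} Let $K\in\AC'$. Apply the first step to $W_K$
acting on $K^\perp$ and to the line $U\cap K^\perp$. This proves~(a), and gives a
morphism $\ZC'_K\to\ZC_K$. The composite
$$(T^*K\times\ZC'_K)^\circ\longrightarrow(T^*K\times\ZC_K)^\circ
\xrightarrow{\ \gamma_K\ }\ZC$$
extends $\sigma$, because all the maps $\gamma$ are induced by the identity of
$T^*V_\reg$. By the remark following Lemma~\ref{lem:local}, $\sigma$ extends to a
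morphism $\iota:\ZC'\to\overline{\SC}$.

By~\eqref{eq:symbole} and~\eqref{eq:dominant}, the map $\iota^*$ is the restriction
from $V^*$ to $U^*$ on $\C[V^*]^W$. It is also the restriction on $\C[V]^W$. Thus
$\iota$ is finite. It is generically injective and $\ZC'$ is normal, so it is the
normalization. It is equivariant and Poisson because $\sigma$ is. This proves~(b).

{\it Third step.} For $z\in\Zb^\tau$, consider the polynomial function
$$\Theta_z(v,v^*)=\frac1{|P|\la f,f\ra}\sum_{g\in P\tau}\Tr(zg,M(v^*)_v)\overline{f(g)}$$
on $U\times U^*$. By Lemmas~\ref{lem:support} and~\ref{lem:infini},
$\Theta_z(v,sv^*)=\sum_{w\in W'}z(\sigma(v,\xi_w(s)))$ for large $s$. Make the same
construction for $W'$ acting on $U$, with trivial automorphism, trivial parabolic
subgroup and $f=1$. Its points $\xi_w(s)$ also satisfy~\eqref{eq:fibre}, by the
description of $\iota^*$. So they are the same points, and the resulting polynomial
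$\Theta'_{\iota^*z}$ equals $\Theta_z$. At $(0,0)$ this reads
$$\sum_{\chi\in\Irr(W)^\tau}m(\chi)\,z(p_\chi)=\sum_{\psi\in\Irr(W')}\psi(1)^2\,z(\iota(p_\psi)).$$
The algebra $\Zb^\tau$ separates the points of $\ZC^\tau$, so~(c) follows.\qed

\section{Gaudin operators}\label{sec:gaudin}

\subsection{Definition}
A {\it Gaudin module} is a finite dimensional vector space $E$ with endomorphisms
$(A_H)_{H\in\AC}$ such that, for every subspace $U$, the sum
$A_U=\sum_{H\supset U}A_H$ commutes with each of its terms. For example, a
$W$-module is a Gaudin module, with $A_H=a_H$. The condition for $U$ of codimension
two is the usual criterion for the operators
$$D_y(v)=\sum_{H\in\AC}\frac{\la y,\alpha_H\ra}{\la v,\alpha_H\ra}\,A_H
\qquad(y\in V)$$
to commute, for each $v\in V_\reg$. They make $\C[V_\reg]\otimes E$ a coherent sheaf
on $T^*V_\reg$. Let $\Lambda(E)$ be its support cycle. Its fiber over $v$ is the
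joint spectrum of the $D_y(v)$, counted with multiplicities. For $\chi\in\Irr(W)$,
the cycle $\Lambda(\chi)$ is that of $\Delta(\chi)$, so it is attracted to $p_\chi$.

Both $\Lambda$ and the trace extend linearly to {\it virtual} Gaudin modules, that
is, to formal complex linear combinations.

\subsection{Rigidity}

\begin{theo}\label{theo:rigidite}
Let $n=\dim V$ and let $\theta$ be a virtual Gaudin module. Assume that:
\begin{itemize}
\item[(1)] the cycle $\Lambda(\theta)$ is $W$-invariant, and its support maps into
$\ZC^\att$;
\item[(2)] for every complete flag $V\supset U_1\supset\cdots\supset U_n=0$ and all
$j_1,\dots,j_n\ge0$, we have $\Tr(A_{U_1}^{j_1}\cdots A_{U_n}^{j_n},\theta)=0$.
\end{itemize}
Then $\Lambda(\theta)=0$.
\end{theo}

\begin{proof}
We use induction on $n$, the case $n=0$ being clear. After adding hyperplanes on
which $k$ and $A$ are zero, we may assume that the intersection of $\AC$ is $0$. The
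operator $A_0=D_v(v)$ commutes with all the $A_H$, and the projectors onto its
generalized eigenspaces are polynomials in $A_0$. So we may assume that it has a
single eigenvalue $e$. Then $\Lambda(\theta)$ defines a combination of
$n$-dimensional components of $\ZC^\att\cap\ZC_e$, where $\ZC_e=\eu^{-1}(e)$.

Consider the quotient
$$\MC=(\ZC_e\setminus\ZC^\rep)/\C^\times.$$
The stabilizers are finite. Cycles on $\MC$ are understood on the quotient stack,
which has the same homology. The image $\mathcal{L}$ of $\ZC^\att$ in $\MC$ is
projective, of dimension $n-1$, and $\Lambda(\theta)$ descends to a cycle $\Lambda$ on
$\mathcal{L}$. It is enough to prove that its class in
$\mathrm{H}_{2n-2}(\mathcal{L})$ is zero.

{\it First step: the map
$\mathrm{H}_{2n-2}(\mathcal{L})\to\mathrm{H}_{2n-2}(\MC)$ is injective.} The variety
$\MC$ is projective over the affine quotient $\MC_0=\ZC_e/\!\!/\C^\times$, which has
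dimension at most $2n-2$. Let $\Sigma\subset\MC_0$ be the finite image of the fixed
points. The orbits outside $\ZC^\att\cup\ZC^\rep$ are closed, so
$\MC\setminus\mathcal{L}$ maps bijectively onto $\MC_0\setminus\Sigma$. Therefore
$\mathrm{H}_{2n-1}(\MC,\mathcal{L})=\mathrm{H}_{2n-1}(\MC_0,\Sigma)$, and this is zero
because $\MC_0$ is affine.

{\it Second step: removal of the lines.} The map $\pi$ induces
$\bar\pi:\MC\to\mathbb{P}(V)/W$, and the flats of $\AC$ stratify the target. Let $U$
be a flat of codimension $j<n$. Its stratum $S$ is an affine variety of dimension
$n-1-j$. Let $v\in U$ represent a point of $S$, and let $B\subset U$ be an affine
hyperplane through $v$ which misses $0$. On $T^*U\times\ZC_U$, the equation $\eu=e$
can be solved for one coordinate of $U^*$. So Lemma~\ref{lem:local} shows that, near
$v$, the map $\bar\pi$ is the quotient by a finite group of
\begin{equation}\label{eq:carte}
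T^*B\times\ZC_U\longrightarrow B\times U^\perp/W_U.
\end{equation}

Let $i$ be the inclusion of $S$. The stalks of the constructible complex
$i^!R\bar\pi_*\C$ are thus direct summands of
$\mathrm{H}^\bullet(\ZC_U,\ZC_U\setminus\ZC_U^\rep)$. By Braden's
theorem~\cite[Theo.~1]{braden}, applied to the constant sheaf on the normal variety
$\ZC_U$, this last space is isomorphic to $\mathrm{H}^\bullet_c(\ZC_U^\att)$. So it
lies in degrees at most $2j$. By Artin vanishing,
$\mathrm{H}^\bullet(S,i^!R\bar\pi_*\C)$ lies in degrees at most $n-1+j$.

Let $\MC^\flat\subset\MC$ be the preimage of the strata with $j\le n-2$. We conclude
that $\mathrm{H}_{2n-2}(\MC^\flat)=0$. Hence $\mathrm{H}_{2n-2}(\MC)$ injects into
$\mathrm{H}_{2n-2}(\MC,\MC^\flat)$. By excision, this group is a direct sum of local
terms, indexed by the orbits of flats of dimension one.

{\it Third step: the local terms vanish.} Let $\ell=\C v_0$ be such a flat. Let
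$\mathcal{B}$ be the image of a small ball around $0$ in $\ell^\perp/W_\ell$, and let
$\mathcal{U}$ be its preimage in $\ZC_\ell$. In the chart~\eqref{eq:carte}, the cycle
$\Lambda$ becomes a cycle $\Lambda^1$ on $\mathcal{U}$, finite over $\mathcal{B}$. We
must show that its class in
$\mathrm{H}_{2n-2}(\mathcal{U},\mathcal{U}\setminus\ZC_\ell^\rep)$ is zero.

For $0<|s|\le1$, let $\Lambda^s$ be the part of $s^{-1}\cdot\Lambda^1$ lying over
$\mathcal{B}$. The map $\varpi$ of $\ZC_\ell$ is bounded on the support of
$\Lambda^1$, so it tends uniformly to $0$ on the support of $\Lambda^s$ as $s\to0$.
Since $(\pi,\varpi)$ is finite, the closure of this algebraic family is finite over
$\mathcal{B}\times\{|s|\le1\}$. Its fiber $\Lambda^0$ at $s=0$ therefore has the same
class as $\Lambda^1$, is finite over $\mathcal{B}$, and is supported in
$\ZC_\ell^\att$.

Over a regular point $v'\in\ell^\perp$, the cycle $\Lambda^s$ is the joint spectrum on
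$\theta$ of the operators $sD_y(v_0+sv')$, for $y\in\ell^\perp$. As $s\to0$, these
converge to
$$\sum_{H\supset\ell}\frac{\la y,\alpha_H\ra}{\la v',\alpha_H\ra}\,A_H.$$
So $\Lambda^0$ is given by $\Lambda(\theta_\ell)$, where $\theta_\ell$ is obtained from
$\theta$ by keeping only the $A_H$ with $H\supset\ell$. It follows that $\theta_\ell$
satisfies~(1) for $W_\ell$ acting on $\ell^\perp$. It satisfies~(2) as well: take the
flags with $U_{n-1}=\ell$, and $j_n=0$. By induction, $\Lambda^0=0$.
\end{proof}

\section{Unipotent characters}\label{sec:unip}

\boite{{\bf Hypothesis.} {\it From now on $\Gb$, $F$, $V$, $W$, $\phi$, $d$ and $\zeta$
are as in the introduction. The set $\AC$ consists of the reflecting hyperplanes, and
$k_{H,0}=1$, $k_{H,1}=0$ for all $H$. We identify class functions on $W\phi$ and on
$W\zeta^{-1}\phi$.}}

\subsection{Recollection}\label{sub:rappels}
For a virtual unipotent character $\rho$, put
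$f_\rho(w\phi)=\la\rho,R^\Gb_{\mathbf{T}_w}(1)\ra$. The map $\rho\mapsto f_\rho$ turns
Lusztig induction $R$ and Lusztig restriction ${}^*R$ into induction and restriction
of class functions on cosets. This follows from transitivity and from the Mackey
formula with a torus. A general reference for this subsection is~\cite{GeMa}.

\smallskip
{\bf (U1)} If $\rho$ is irreducible, then $f_\rho$ is a non-zero combination of the
$\tilde\chi$, with $\chi$ in a single Lusztig family~\cite[Theo.~4.23]{lusztig}. On
this family, $c(\chi)$ is constant and equal to
$$c(\rho)=2|\AC|-a_\rho-A_\rho,$$
where $a_\rho$ and $A_\rho$ are the valuation and the degree of the generic degree of
$\rho$ (see~\cite[\S4.26 and \S5.11]{lusztig}).

\smallskip
{\bf (U2)} A $d$-split Levi subgroup $\Lb$ corresponds to a coset $P\tau$, where
$\tau\in W\zeta^{-1}\phi$, the space $U$ of vectors fixed by $P$ and $\tau$ satisfies
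$P=W_U$, and $N_{\Gb^F}(\Lb)/\Lb^F=N_W(U)/P$. Each subspace $U'\subset U$ gives a
$d$-split Levi subgroup $\Mb_{U'}\supset\Lb$, with coset $W_{U'}\tau$. If $g\in P\tau$
and $V^g\ne U$, then the torus of type $g$ lies in a proper $d$-split Levi subgroup
of $\Lb$. So $f_\lambda(g)=0$ for every $d$-cuspidal $\lambda$.

\smallskip
{\bf (U3)} By~\cite[Theo.~3.2]{BMM}, the sets of constituents of the
$R_\Lb^\Gb\lambda$ partition the unipotent characters, when $(\Lb,\lambda)$ runs over
the conjugacy classes of $d$-cuspidal pairs. Induction from a $d$-split Levi subgroup
sends each series into the span of the series of the same pair. The group
$W'=W_\Gb(\Lb,\lambda)$ is a reflection group on $U$. For $\Mb=\Mb_{U'}$, there are
signs $\epsilon_\psi$ and a bijection $\psi\mapsto\rho_\psi$ from $\Irr(W'_{U'})$ onto
the series of $(\Lb,\lambda)$ in $\Mb$. These are $W'$-equivariant, and
$\psi\mapsto\epsilon_\psi\rho_\psi$ carries induction to Lusztig induction.

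We call such a system a {\it labelling}. In part~(d) of Theorem~A, compatibility with
induction is required for every inclusion $\Mb\subset\Mb'$ of $d$-split Levi subgroups
containing $\Lb$. Parts (a) to (c) use it only in the form
$R_\Lb^\Mb\lambda=\sum_\psi\epsilon_\psi\psi(1)\rho_\psi$.

\smallskip
{\bf (U4)} For $K\in\AC'$, let $\rho_{K,j}$ be the unipotent character of $\Mb_K^F$
labelled by the character $\det^{-j}$ of the cyclic group $W'_K$. The parameter
$k'=k_{\Lb,\lambda}$ is given by
\begin{equation}\label{eq:hecke}
e_Kk'_{K,j}=c(\rho_{K,j})-c(\lambda).
\end{equation}
Up to a constant depending on $K$, which changes neither algebra, these are the
exponents of the cyclotomic Hecke algebra of~\cite{BM}. Indeed, suppose that the
generator attached to $K$ has eigenvalues $u_j$, with $u_j$ a root of unity times
$q^{m_j}$. The defining property of this algebra is that the degree of $\rho_{K,j}$ is
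$\pm(R_\Lb^{\Mb_K}\lambda)(1)$ divided by the Schur element
$\prod_{i\ne j}(1-u_j/u_i)$. The valuation and the degree of this element add up to
$e_Km_j-\sum_im_i$. So $e_Km_j-c(\rho_{K,j})$ is independent of $j$.

\subsection{Families}

\begin{prop}\label{prop:familles}
The point $p_\chi$ depends only on the Lusztig family of $\chi$.
\end{prop}

\begin{proof}
The statement concerns $W$ alone, so we may assume that $\Gb$ is split. For
$\chi\in\Irr(W)$, let $\rho_\chi$ be the corresponding principal series character. It
lies in the family of $\chi$, so $\omega_0$ acts on $f_{\rho_\chi}$ by $c(\chi)$. The
same holds in split Levi subgroups, and Harish-Chandra restriction of the $\rho_\chi$
corresponds to restriction of the $\chi$.

The value of a class function on $\omega_{U_1}^{j_1}\cdots\omega_{U_n}^{j_n}$ is
computed by alternately multiplying by a power of $\omega_{U_i}$ and restricting to
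$W_{U_{i-1}}$. So $\chi$ and $f_{\rho_\chi}$ take the same value there; this
observation is due to Michel~\cite{michel}. Theorem~\ref{theo:rigidite} now gives
$\Lambda(\chi)=\Lambda(f_{\rho_\chi})$.

Let $\chi_0$ be the special character of a Lusztig family $\FG$. The row of the Fourier
matrix indexed by $\chi_0$ is positive~\cite[\S4.14 and Theo.~4.23]{lusztig}. Hence
$\Lambda(\chi_0)=\sum_{\chi\in\FG}b_\chi\Lambda(\chi)$, with all $b_\chi>0$. Each
$\Lambda(\chi)$ is effective and non-zero, so its support lies in that of
$\Lambda(\chi_0)$. Taking limits under $\C^\times$ gives $p_\chi=p_{\chi_0}$.
\end{proof}

By (U1), each unipotent character $\rho$ now determines a point $p_\rho$. For a
unipotent character $\lambda$ of $\Lb^F$, we view $p_\lambda$ in $\ZC_U$.

\begin{lem}\label{lem:stab}
An element of $N_{\Gb^F}(\Lb)/\Lb^F$ fixes $p_\lambda$ if and only if it fixes
$\lambda$.
\end{lem}

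\begin{proof}
Only the direct implication needs proof. A parabolic subgroup of an irreducible Weyl
group has at most one component not of type $A$. So our element normalizes the product
of the components of $P$ of type $A$, and each of the other components. We treat these
factors separately. Their Calogero-Moser families are the Lusztig families in types
$A$ and $D$~\cite{gordon,bellamy-D}. In type $A$ the families are singletons, and we
are done. In the other types, graph automorphisms fix all unipotent characters, except
for some characters in split type $D$, each of which is alone in its
family~\cite[Theo.~4.5.11]{GeMa}.
\end{proof}

\subsection{Proof of Theorem A}
Put $p=p_\lambda$ and $f=f_\lambda$. By (U1), (U2) and
Proposition~\ref{prop:familles}, $f$ is a cuspidal function at $p$. So
{\bf part~(a)} follows from Corollary~\ref{coro:cusp}. By Lemma~\ref{lem:stab} and
(U3), the hypotheses of Section~\ref{sec:feuilles} hold, with $W'=W_\Gb(\Lb,\lambda)$.

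Let $\rho$ be in the series of $(\Lb,\lambda)$ in $\Mb=\Mb_{U'}$. By (U3), the only
characters of $\Lb^F$ that can be reached from $\rho$ by successive Lusztig
restrictions along $d$-split Levi subgroups are conjugates $\lambda'$ of $\lambda$. By
Lemma~\ref{lem:stab},
\begin{equation}\label{eq:orth}
\la f_{\lambda'},f\ra=0\qquad\text{for such $\lambda'\ne\lambda$.}
\end{equation}
In particular $\la\Res f_\rho,f\ra=\la\rho,R_\Lb^\Mb\lambda\ra\la f,f\ra$. Now project
the equality $\Ind f=\sum_\rho\la\rho,R_\Lb^\Mb\lambda\ra f_\rho$ onto the
Calogero-Moser family of a point $r\in\ZC_{U'}^{\C^\times}$, restrict to $P\tau$, and
pair with $f$. We get
\begin{equation}\label{eq:mult}
\sum_{\chi\in\FG_r^\tau}m(\chi)=\sum_{p_\rho=r}\la\rho,R_\Lb^\Mb\lambda\ra^2.
\end{equation}
For $U'=K\in\AC'$, this shows that the cycle of Theorem~\ref{theo:feuille}(a) is
$\sum_j[c(\rho_{K,j})-c(\lambda)]$. By~\eqref{eq:hecke}, we may take
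$k'=k_{\Lb,\lambda}$ in Theorem~\ref{theo:feuille}(b), and {\bf part~(b)} follows.

For $U'=0$, formula~\eqref{eq:mult} and Theorem~\ref{theo:feuille}(c) give the equality
in {\bf part~(c)}, for every fixed point $r$ of $\ZC$. Since $\iota$ is finite and
surjective, the fixed points of $\overline{\SC}_{\Lb,\lambda}$ are the $\iota(p_\psi)$.
The first sentence of~(c) follows.

\smallskip
It remains to prove {\bf part~(d)}. For $K\in\AC'$, put $A_K=\omega_K-\omega_U$. This
element of $\C W$ commutes with $\tilde P$. Each hyperplane of $\AC$ not containing $U$
contains exactly one $K$. So, for $U'\subset U$,
\begin{equation}\label{eq:somme}
A_{U'}=\sum_{K\supset U'}A_K=\omega_{U'}-\omega_U.
\end{equation}
Hence the $\tilde P$-multiplicity spaces of a $\tilde W$-module are Gaudin modules for
$\AC'$. For each $\rho$ in the series, a suitable combination of them is a virtual
Gaudin module $\theta_\rho$ with
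$$\Tr(b,\theta_\rho)=\frac1{|P|\la f,f\ra}\sum_{g\in P\tau}f_\rho(bg)\overline{f(g)}$$
for all products $b$ of elements $A_K$. The same definition applies in each
$\Mb_{U'}$.

{\it The support of $\Lambda(\theta_\rho)$.} This cycle is $W'$-invariant, since $f$ is.
By~\eqref{eq:gaudin} with $v^*=0$, its weight at $(v,\xi)$ is
$$\frac1{\la f,f\ra}\sum_\chi\la f_\rho,\tilde\chi\ra\,\la\Delta(\tilde\chi)_{v,\xi},f\ra.$$
If this is non-zero, Lemma~\ref{lem:support} shows that $\sigma(v,\xi)$ lies in the
support of $\Delta(\chi)$, for some $\chi$ in the family of $\rho$. Thus
\begin{equation}\label{eq:attire}
\text{\it $\iota$ maps the support of $\Lambda(\theta_\rho)$ into the set attracted to $p_\rho$.}
\end{equation}
As $\iota$ is finite, this support lies in $(\ZC')^\att$.

{\it The traces along flags.} Let $C_{U'}$ be the central element of $\C W'_{U'}$ which
acts on each $\psi$ by $c(\rho_\psi)-c(\lambda)$. Consider a chain
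$U\supset U_1\supset\cdots\supset U_n$, a character $\psi\in\Irr(W'_{U_i})$ for $i=n$,
and $\rho=\rho_\psi$. We compute
$\Tr(A_{U_1}^{j_1}\cdots A_{U_n}^{j_n},\theta_\rho)$ by alternately multiplying and
restricting. By (U1) and~\eqref{eq:somme}, this amounts to starting from $\rho$,
multiplying each unipotent character $\rho'$ of $\Mb_{U_i}^F$ by
$(c(\rho')-c(\lambda))^{j_i}$, and applying ${}^*R$. By~\eqref{eq:orth}, the last step
extracts the coefficient of $\lambda$. The labelling is compatible with induction, so
\begin{equation}\label{eq:tours}
\Tr(A_{U_1}^{j_1}\cdots A_{U_n}^{j_n},\theta_{\rho_\psi})
=\epsilon_\psi\,\psi(C_{U_1}^{j_1}\cdots C_{U_n}^{j_n}).
\end{equation}

Let $a'_K$ and $\omega'_{U'}$ be the elements of $\C W'$ attached to $k'$. We have
$C_K=a'_K$ by~\eqref{eq:hecke}. Apply~\eqref{eq:tours} to both sides of the equality
$A_{U'}=\sum_{K\supset U'}A_K$. This gives
$\psi(C_{U'})=\sum_{K\supset U'}\psi(a'_K)$ for all $\psi\in\Irr(W'_{U'})$. Therefore
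$C_{U'}=\omega'_{U'}$.

{\it Conclusion.} For $\psi\in\Irr(W')$, we have shown that
$\theta_{\rho_\psi}-\epsilon_\psi\psi$ satisfies both hypotheses of
Theorem~\ref{theo:rigidite}, for $W'$ acting on $U$ with parameter $k'$. Hence
$$\Lambda(\theta_{\rho_\psi})=\epsilon_\psi\,\Lambda(\psi).$$
The right side is non-zero and is attracted to $p_\psi$. By~\eqref{eq:attire},
$\iota(p_\psi)=p_{\rho_\psi}$.\qed

\section{Complements}

\subsection{Irreducible components}
We do not claim that every leaf of $\ZC^\tau$ comes from a series. The open leaves do.

\begin{coro}\label{coro:composantes}
Every irreducible component of $\ZC^\tau$ is equal to $\overline{\SC}_{\Lb,\lambda}$ for
some unipotent $d$-cuspidal pair $(\Lb,\lambda)$.
\end{coro}

\begin{proof}
Let $r$ be a general point of the component, and let $v\in V$ lie over $\pi(r)$. Change
$\tau$ within its coset so that it fixes $v$. Let $U$ be the space of vectors fixed by
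$W_v$ and $\tau$, and let $\Lb$ be the corresponding Levi subgroup. Then
$r=\gamma_U(v,\xi,r')$, and near $r$ the variety $\ZC^\tau$ is isomorphic to
$T^*U\times\ZC_U^\tau$.

Since $r$ is general, the stabilizer of $v$ does not drop nearby. So the component of
$\ZC_U^\tau$ through $r'$ lies in $\ZC_U^\rep$, and $\eu$ is constant on it. This
component is a Poisson subvariety, so $\C^\times$ acts trivially on it. Thus $r'$ is an
isolated point of $\ZC_U^\tau$, fixed by $\C^\times$.

The family $\FG_{r'}$ has a unique member of minimal
$b$-invariant~\cite[Theo.~7.4.1]{BR}, which must be $\tau$-stable. So $r'=p_\lambda$ for
some unipotent character $\lambda$ of $\Lb^F$. If $\lambda$ were not $d$-cuspidal,
Theorem~A(c) for $\Lb$ would show that $r'$ is not isolated. Hence $(\Lb,\lambda)$ is a
$d$-cuspidal pair, and the component is $\overline{\SC}_{\Lb,\lambda}$.
\end{proof}

\subsection{Examples}

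\begin{exemple}[Type $G_2$]
Take $d=6$. The principal series has six characters, and $c(\rho)$ takes the values
$0,6,6,6,6,12$ on them. So the normalization of the two-dimensional component of
$\ZC^{\mu_6}$ is the surface $xy=z(z-6)^4(z-12)$. This is one of the cases checked by
direct computation in~\cite{cm-unip}.
\end{exemple}

\begin{exemple}[Type $E_8$]
Take $d=1$. The proper Levi subgroups with a cuspidal unipotent character, other than
the torus, have types $D_4$, $E_6$ and $E_7$. The corresponding Hecke algebras have type
$F_4$ with parameters $(q,q,q^4,q^4)$, type $G_2$ with parameters $(q,q^9)$, and type
$A_1$ with parameter $q^{15}$ (see~\cite{GeMa}). So the Calogero-Moser space of $E_8$
has leaves of dimensions $8$, $4$ and $2$ whose normalized closures are the
Calogero-Moser spaces of $F_4$, $G_2$ and $A_1$ at the parameters $(1,4)$, $(1,9)$ and
$15$. It also has a cuspidal point, given by the family of the cuspidal unipotent
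characters of $E_8(q)$.
\end{exemple}

\end{document}
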